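\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[reqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{claimproof}{\begin{proof}\renewcommand*{\qedsymbol}{$\blacksquare$}}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Hamilton Decompositions of Regular Tripartite Tournaments\\ and Dense Regular Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
K\"uhn and Osthus conjectured that every regular tripartite tournament decomposes into Hamilton cycles, and Granet found a counterexample. We prove that for every sufficiently large $r$ there are exactly three counterexamples with partite classes of size $r$. This settles the last case of Kelly's problem for large regular multipartite tournaments. Our method gives a general characterization: a large $d$-regular digraph on $n$ vertices without sparse cuts has a Hamilton decomposition if and only if it decomposes into cycle factors in which every cycle is longer than $n/d$. For oriented graphs with $d\ge(1/4+o(1))n$, the only obstruction is a single triangle, and there are always $d-1$ edge-disjoint Hamilton cycles. The bounds $n/d$, $1/4$ and $d-1$ are all best possible.
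\end{abstract}

\section{Introduction}\label{sec:intro}

Hamilton cycles are a classical topic in the theory of tournaments. By a theorem of Camion~\cite{Camion}, strong connectivity guarantees one. Kelly conjectured in 1968 that a regular tournament even has a \emph{Hamilton decomposition}, that is, a partition of its edges into Hamilton cycles. Here a digraph is \emph{$d$-regular} if all its indegrees and outdegrees equal $d$. K\"uhn and Osthus~\cite{KO13} proved this for large tournaments. In fact they decomposed every large regular robust outexpander of linear degree, and hence every large $d$-regular oriented graph on $n$ vertices with $d\ge(3/8+o(1))n$.

The same questions arise for \emph{$c$-partite tournaments}, the orientations of complete $c$-partite graphs. A \emph{cycle factor} is a spanning collection of vertex-disjoint cycles, and it is a \emph{$(p,q)$-cycle-factor} if it consists of two cycles, of lengths $p$ and $q$. Yeo~\cite{Yeo} proved that every regular multipartite tournament is Hamiltonian. Recently Chang, Wang, Wei and Yan~\cite{CWWY} found balanced cycles and, for $c\ge4$, all $(p,q)$-cycle-factors in regular $c$-partite tournaments with large classes. Hamilton decompositions of large regular $c$-partite tournaments were obtained by K\"uhn and Osthus~\cite{KO14} for $c\ge4$, and by Granet~\cite{Granet} for $c=2$, where they had been conjectured by Jackson~\cite{Jackson}. The remaining case was the subject of the following conjecture.

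\begin{conjecture}[K\"uhn and Osthus~\cite{KO14}]\label{conj}
Every regular tripartite tournament has a Hamilton decomposition.
\end{conjecture}

Granet~\cite{Granet} disproved Conjecture~\ref{conj} by reversing one triangle in a blow-up of the directed triangle. Di Braccio, Lada, Patel, Pehova and Skokan~\cite{DBLPPS} then showed that a regular tripartite tournament with classes of size $r$ contains $(1-o(1))r$ edge-disjoint Hamilton cycles. Their stability theorem is also the basis of the tripartite case in~\cite{CWWY}. It remained open which of these tournaments can be decomposed completely.

We answer this question for large $r$. Take classes $V_i=U_i\cup\{u_i\}$ for $i\in\mathbb Z_3$, where $|U_i|=r-1$, and direct all edges between $U_i$ and $U_{i+1}$ towards $U_{i+1}$. Define three regular tripartite tournaments by directing the other edges as follows, for all $i\in\mathbb Z_3$:
\begin{align*}
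G_1(r):&\quad U_{i-1}\to u_i\to U_{i+1}\quad\text{and}\quad u_{i+1}\to u_i;\\
G_2(r):&\quad U_{i+1}\to u_i\to U_{i-1}\quad\text{and}\quad u_{i+1}\to u_i;\\
G_3(r):&\quad U_{i+1}\to u_i\to U_{i-1}\quad\text{and}\quad u_i\to u_{i+1}.
\end{align*}
The first is Granet's example, and the other two appear to be new. They are pairwise non-isomorphic for $r\ge3$, because the $u_i$ are the only vertices without a twin.

\begin{theorem}\label{thm:tri}
For all sufficiently large $r$, a regular tripartite tournament with classes of size $r$ has a Hamilton decomposition if and only if it is not isomorphic to $G_1(r)$, $G_2(r)$ or $G_3(r)$. Each of these three decomposes into $r-1$ Hamilton cycles and one $(3,3r-3)$-cycle-factor.
\end{theorem}

This is an instance of a general phenomenon. A digraph on a vertex set $V$ is \emph{$\rho$-cut-dense} if, for every $T\subseteq V$, at least $\rho|T||V\setminus T|$ edges go from $T$ to $V\setminus T$. This is much weaker than robust outexpansion: it is satisfied by blow-ups of directed cycles, for example. Every regular digraph decomposes into cycle factors by K\"onig's theorem. Our main result says that if cycles of bounded length can be avoided in such a decomposition, then all the factors can be made Hamiltonian.

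\begin{theorem}\label{thm:main}
For every $\rho>0$ there exists $n_0$ such that the following holds. A $\rho$-cut-dense $d$-regular digraph on $n\ge n_0$ vertices has a Hamilton decomposition if and only if it has a decomposition into cycle factors in which every cycle has length greater than $n/d$.
\end{theorem}

Jackson~\cite{Jackson} also conjectured that $d$-regular oriented graphs with $d>2$ and at most $4d+1$ vertices are Hamiltonian. Lo, Patel and Y{\i}ld{\i}z~\cite{LPY} proved this for large orders. Asymptotically the same degree suffices for a decomposition, apart from one obstruction. Call a triangle \emph{locked} if every cycle factor contains all of its edges or none of them.

\begin{theorem}\label{thm:quarter}
For every $\alpha>0$ there exists $n_0$ such that the following holds. A $d$-regular oriented graph on $n\ge n_0$ vertices with $d\ge(1/4+\alpha)n$ has a Hamilton decomposition if and only if it has no locked triangle. If it has a locked triangle, then it decomposes into $d-1$ Hamilton cycles and one $(3,n-3)$-cycle-factor.
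\end{theorem}

The disjoint union of two regular tournaments of the same order shows that $1/4$ is optimal. The bound $n/d$ in Theorem~\ref{thm:main} is also sharp; see Section~\ref{sec:frames}.

Several ingredients of the proof have earlier sources. We split the bipartite double of the digraph into expanding parts, in the spirit of~\cite{KLOS,GL,LPY}. As in~\cite{CKLOT,Granet,DBLPPS}, we place the exceptional edges in small balanced path systems, and we find Hamilton cycles by contracting paths. Our approximate decomposition follows ideas from~\cite{FLS,GGKLO}. The two new steps are an exact division of the exceptional edges into groups that are acyclic by construction, and an absorber made of a bounded number of overlapping \emph{windows}. The windows let us apply the theorem of K\"uhn and Osthus as a black box, although the digraph is not an expander.

\medskip
\noindent\textbf{Organization.}
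Section~\ref{sec:prep} contains the tools. In Section~\ref{sec:frames} we state a structural result, Theorem~\ref{thm:frame}, and deduce Theorem~\ref{thm:main}. Theorems~\ref{thm:tri} and~\ref{thm:quarter} are derived from it in Section~\ref{sec:oriented}. Its proof occupies Sections~\ref{sec:exceptional} and~\ref{sec:complete}.

\section{Preliminaries}\label{sec:prep}

\subsection{Notations}

Digraphs have no loops or parallel edges. They may have cycles of length two, while \emph{oriented graphs} do not. Paths and cycles in digraphs are directed. We write $\delta^0$ and $\Delta^0$ for the minimum and maximum over all indegrees and outdegrees, and $A\to B$ if all edges from $A$ to $B$ are present. A set $F$ of edges is identified with the spanning subgraph it forms, and $V(F)$ is the set of vertices incident with an edge of $F$.

The \emph{bipartite double} of a digraph $G$ has two \emph{copies} $v^+,v^-$ of every vertex $v$, and an edge $u^+v^-$ for every $uv\in E(G)$. We use the same name for a subgraph of $G$ and for the corresponding subgraph of the double.

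A graph is $\rho$-cut-dense if the corresponding symmetric digraph is. A $\rho$-cut-dense digraph on $N$ vertices has $\delta^0\ge\rho(N-1)$. A \emph{$(\kappa,\eta)$-graph} is a $\kappa$-cut-dense bipartite graph with classes of equal size, in which any two degrees differ by at most $\eta N$, where $N$ is the number of vertices.

We write $a=b\pm c$ for $|a-b|\le c$, and $a\ll b$ if $a$ is positive and sufficiently small in terms of $b$ and all constants to the right of $b$. An event holds \emph{with high probability} if its failure probability tends to zero faster than every negative power of the number of vertices.

\subsection{Robust outexpanders}

An $N$-vertex digraph is a \emph{robust $(\nu,\tau)$-outexpander} if, for every set $A$ with $\tau N\le|A|\le(1-\tau)N$, at least $|A|+\nu N$ vertices have $\nu N$ or more inneighbors in $A$.

\begin{lemma}[K\"uhn, Osthus and Treglown~\cite{KOT}]\label{lem:KOT}
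Let $1/N\ll\nu\le\tau\ll\kappa<1$. Every robust $(\nu,\tau)$-outexpander on $N$ vertices with $\delta^0\ge\kappa N$ has a Hamilton cycle.
\end{lemma}

\begin{lemma}[K\"uhn and Osthus~\cite{KO13}]\label{lem:KO}
Let $1/N\ll\nu\le\tau\ll\kappa<1$. Every regular robust $(\nu,\tau)$-outexpander on $N$ vertices of degree at least $\kappa N$ has a Hamilton decomposition.
\end{lemma}

\subsection{Other useful tools}

We use the Chernoff bounds for binomial and hypergeometric variables (see~\cite{JLR}) and the following inequalities.

\begin{lemma}[see McDiarmid~\cite{McD}]\label{lem:McD}
If $Y$ is a function of independent random variables and changing the $i$th of them changes $Y$ by at most $c_i$, then $\mathbb P(|Y-\mathbb EY|\ge a)\le2\exp(-2a^2/\sum_ic_i^2)$. If $Y$ is a function of a uniformly random permutation of $[N]$ and every transposition changes $Y$ by at most $c$, then $\mathbb P(|Y-\mathbb EY|\ge a)\le2\exp(-a^2/(2c^2N))$.
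\end{lemma}

\begin{lemma}\label{lem:flow}
Let $f$ be an integral flow whose net outflow at every node is divisible by $t$. Then $f$ is a sum of $t$ integral flows, each having the same net outflows as $f/t$ and taking the value $\lfloor f(a)/t\rfloor$ or $\lceil f(a)/t\rceil$ on every arc $a$.
\end{lemma}

\begin{proof}
By the integrality theorem for flows, $f/t$ can be rounded to one such flow. Subtract it and use induction on $t$.
\end{proof}

\subsection{Cut-dense graphs}

The lemmas in this subsection are of a standard kind. We prove them in the form we need.

\begin{lemma}\label{lem:robust}
Let $1/N\ll\nu\ll\mu$ and $1/N\ll\theta\le1$. Let $D$ be a $\mu$-cut-dense digraph or graph on $N$ vertices.

\textnormal{($i$)} After deleting at most $\nu N$ vertices and a subgraph with $\Delta^0\le\nu N$, the remainder is $\nu$-cut-dense and has a path of length at most $1/\nu$ from any vertex to any other.

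\textnormal{($ii$)} Partition all but at most $\nu\theta N$ vertices into blocks of size at most two, and retain each block independently with probability $\theta$. With high probability, the retained vertices together with any set of vertices outside the blocks induce a $\nu$-cut-dense subgraph.

\textnormal{($iii$)} If each edge is retained independently with probability $\theta$, then with high probability the result is $(\theta\mu/2)$-cut-dense.
\end{lemma}

\begin{proof}
Put $\ell=\lceil4/\mu^2\rceil+2$, and give a walk of length $j$ the weight $N^{1-j}$. The \emph{weight} of an ordered pair $(u,v)$ of distinct vertices is the total weight of the $(u,v)$-paths with length between $2$ and $\ell$. An edge lies on at most $jN^{j-1}$ paths of length $j$. Hence a digraph in which all pairs have weight at least $\kappa$ is $(\kappa/\ell^2)$-cut-dense.

We show that all pairs in $D$ have weight at least $\kappa:=(\mu^2/4)^\ell/2$. Let $T_1$ be the outneighborhood of $u$, and obtain $T_{i+1}$ from $T_i$ by adding all vertices with at least $\mu^2N/4$ inneighbors in $T_i$. As long as $T_i$ misses at least $\mu N/2$ vertices, cut-density shows that at least $\mu^2N/4$ vertices are added. So for some $i<\ell$ the set $T_i$ misses fewer than $\mu N/2$ vertices, and then every vertex has at least $\mu^2N/4$ inneighbors in $T_i$. By induction, the walks of length at most $i$ from $u$ to any given vertex of $T_i$ have total weight at least $(\mu^2/4)^{i-1}$. Thus the $(u,v)$-walks with length between $2$ and $\ell$ have weight at least $2\kappa$. Those that repeat a vertex contribute $O(1/N)$.

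The deletions in ($i$) reduce each weight by at most $2\ell^2\nu$, which proves ($i$). For ($ii$), fix any $u\ne v$ and consider the $(u,v)$-paths whose internal vertices lie in blocks. They have weight at least $\kappa/2$, and a path of length $j$ keeps its internal vertices with probability at least $\theta^{j-1}$. By Lemma~\ref{lem:McD}, with high probability the surviving paths have weight at least $\kappa/4$ when $N$ is replaced by $\theta N$ in the definition. The new subgraph has at most $2\theta N$ vertices with high probability, so all its pairs have weight at least $2^{-\ell}\kappa/4$. Part ($iii$) follows from the Chernoff bound and a union bound, since there are at most $2N^s$ cuts whose smaller side has size $s$.
\end{proof}

\begin{lemma}\label{lem:match}
Let $1/N\ll\eta\ll\kappa$. Let $Y$ be a $(\kappa,\eta)$-graph on $N$ vertices with classes $L,R$, and let $\varphi:R\to L$ be a bijection, viewed as a set of auxiliary edges.

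\textnormal{($i$)} $Y$ has a perfect matching $M$ such that $M\cup\varphi$ is a single cycle.

\textnormal{($ii$)} If $Y$ is regular and has no edge $y\varphi(y)$, then $Y$ decomposes into such matchings.
\end{lemma}

\begin{proof}
Put $s=N/2$. Choose $\tau$ with $\eta\ll\tau\ll\kappa$, and let $\nu=\kappa\tau^2/10$. Let $D$ be the digraph on $R$ with an edge $yy'$ whenever $y\ne y'$ and $\varphi(y)y'\in E(Y)$. Then $\delta^0(D)\ge\kappa s$. By Lemmas~\ref{lem:KOT} and~\ref{lem:KO}, it suffices to show that $D$ is a robust $(\nu,\tau)$-outexpander.

Let $A\subseteq L$ with $\tau s\le|A|\le(1-\tau)s$, and let $B$ be the set of vertices with at least $\nu s+1$ neighbors in $A$. Suppose that $|B|<|A|+\nu s$. Then $e(A,R\setminus B)\le2\nu s^2$, and
\[
e(L\setminus A,B)\le\Delta(Y)|B|-\delta(Y)|A|+2\nu s^2\le5\nu s^2.
\]
So fewer than $\kappa\tau^2s^2$ edges leave $A\cup B$, contrary to cut-density.
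\end{proof}

\begin{lemma}\label{lem:degree}
Let $1/N\ll\eta\ll\lambda\ll\kappa$, and let $Y$ be a $(\kappa,\eta)$-graph on $N$ vertices with classes $L,R$. Let $f:V(Y)\to\mathbb Z$ satisfy $f(L)=f(R)$ and $f(x)=(\lambda\pm\eta)N$ for all $x$. Then $Y$ has a spanning subgraph with degree function $f$.
\end{lemma}

\begin{proof}
Put $\lambda'=\lambda N/\Delta(Y)\in[\lambda,1/2]$ and $g(x)=f(x)-\lambda'd_Y(x)$. Then $|g(x)|\le2\eta N$ and $g(L)=g(R)$. By the max-flow min-cut theorem, we need $f(A)-f(B)\le e(A,R\setminus B)$ for all $A\subseteq L$ and $B\subseteq R$. This is equivalent to
\[
g(A)-g(B)\le(1-\lambda')\,e(A,R\setminus B)+\lambda'\,e(L\setminus A,B).
\]
Let $s=\min\{|A\cup B|,N-|A\cup B|\}$. The left side is at most $2\eta Ns$, and the right side is at least $\lambda\kappa sN/2$.
\end{proof}

\begin{lemma}\label{lem:partition}
For every $\rho\in(0,1)$ and $f:(0,1)\to(0,1)$ there is a finite set $\mathcal M\subseteq(0,f(\rho)]$ such that the following holds for large $n$. Let $X$ be a $d$-regular bipartite graph on $2n$ vertices with $d\ge\rho n/2$. Then there are $\mu\in\mathcal M$ and a partition of $V(X)$ into $m\le8/\rho$ parts such that at most $f(\mu)n^2$ edges join different parts, and each part induces a $\mu$-cut-dense graph of minimum degree at least $d/m$.
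\end{lemma}

\begin{proof}
Put $M=\lfloor8/\rho\rfloor$. Choose $\eps_{M+1}\ll\rho,f(\rho)$ and then $\eps_j\le\min\{\eps_{j+1}/2,f(\eps_{j+1}/2)\}$ for $j=M,\dots,1$. Let $m$ be the largest integer for which $V(X)$ has a partition into $m$ parts of size at least $d/2$ with at most $\eps_mn^2$ edges between the parts. Among these partitions take one with the fewest such edges, and let $\mu=\eps_{m+1}/2$.

Each part contains a vertex with at most $d/4$ neighbors outside the part, so it has at least $3d/4$ vertices. Hence any single vertex may be moved to another part. By minimality, every vertex has at least $d/m$ neighbors in its own part.

Let $T$ consist of at most half of a part, and let $e$ count the edges from $T$ to the rest of that part. If $|T|\le d/(2m)$, then $e\ge|T|d/(2m)\ge2\mu|T|n$. If $d/(2m)<|T|<d/2$, then $e\ge|T|d/2-\eps_mn^2\ge\mu n^2$. If $|T|\ge d/2$, then $e>\mu n^2$ by the maximality of $m$.
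\end{proof}

\section{Frames and circuits}\label{sec:frames}

Let $G$ be a $d$-regular digraph with vertex set $V$ of size $n$. A \emph{frame} with $m$ parts is a pair of partitions $V=L_1\cup\dots\cup L_m=R_1\cup\dots\cup R_m$. An edge from $L_p$ to $R_q$ has \emph{type} $(p,q)$, and it is \emph{crossing} if $p\ne q$. The frame is \emph{exact} if $|L_p|=|R_p|\ge d$ for all $p$, in which case $m\le n/d$. A \emph{circuit} is a set of $j\ge2$ edges with types $(p_1,p_2),(p_2,p_3),\dots,(p_j,p_1)$, where $p_1,\dots,p_j$ are distinct. The edges of a circuit need not be incident with each other in $G$.

An edge of type $(p,q)$ is assigned the vector $\partial(p,q)=\mathbf e_p-\mathbf e_q\in\mathbb Z^m$, and $\partial F$ denotes the sum of these vectors over an edge set $F$. Let $\mathbf b$ be the vector with entries $|L_p|-|R_p|$. Every cycle factor $F$ has $\partial F=\mathbf b$, and $\partial E(G)=d\mathbf b$. When $\mathbf b=0$, the types of the crossing edges of $F$ form a multidigraph on $[m]$ with equal indegree and outdegree at every node. This gives the following.

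\begin{fact}\label{fact}
In an exact frame, the crossing edges of any cycle factor, and hence those of $G$, can be partitioned into circuits.
\end{fact}

The next theorem shows that boundedly many crossing edges account for all obstructions.

\begin{theorem}\label{thm:frame}
For every $\rho>0$ there exist $C$ and $n_0$ such that every $\rho$-cut-dense regular digraph $G$ on $n\ge n_0$ vertices has an exact frame with at most $C$ crossing edges and the following property. For every partition of the crossing edges into circuits, $G$ has a decomposition into cycle factors such that, in each factor, every cycle except at most one is contained in one of these circuits.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is clear. Suppose that $F_1,\dots,F_d$ decompose $G$ and have no cycle of length at most $n/d$. Take the frame from Theorem~\ref{thm:frame}, and partition the crossing edges of each $F_i$ into circuits. Each of these circuits lies in a single $F_i$ and has at most $n/d$ edges, so it contains no cycle. Thus Theorem~\ref{thm:frame} gives a Hamilton decomposition.
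\end{proof}

To see that $n/d$ is sharp, fix $m\ge2$. Take sets $U_i$ of size $d-1$ and vertices $w_i$ for $i\in\mathbb Z_m$, with $U_i\to U_{i+1}$, $U_i\to w_i\to U_{i+1}$ and $w_i\to w_{i+1}$. This digraph is $d$-regular and $\rho$-cut-dense for some $\rho=\rho(m)$, and all its cycles have length at least $m=n/d$. In the frame $L_i=U_i\cup\{w_i\}$, $R_i=U_{i+1}\cup\{w_i\}$, the crossing edges form one circuit, namely the cycle $w_1\cdots w_m$. By Fact~\ref{fact}, no Hamilton cycle uses any of them.

\section{Oriented graphs and tripartite tournaments}\label{sec:oriented}

\begin{lemma}\label{lem:three}
Consider an exact frame with at most three parts in a regular oriented graph. Either the crossing edges can be partitioned into circuits none of which contains a cycle, or they form a single circuit which is a triangle.
\end{lemma}

\begin{proof}
A circuit contains a cycle only if it is a triangle. Take a partition into circuits with the fewest triangles, and suppose that it contains a triangle $T=\{e_1,e_2,e_3\}$ and another circuit $T'$. Replacing one edge of $T$ by a different edge never gives a triangle.

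If $|T'|=2$, then some edge of $T'$ has the same type as an edge of $T$, and exchanging the two reduces the number of triangles. If $|T'|=3$ and its types are the reverses of those of $T$, then $T\cup T'$ splits into three circuits of size two. So we may assume that $T'=\{e_1',e_2',e_3'\}$, where $e_i'$ has the type of $e_i$.

By minimality, exchanging $e_i$ with $e_i'$ turns $T'$ into a triangle, both for $i=1$ and for $i=2$. Write $\{e_1,e_2\}=\{ab,bc\}$. Then there are $w,w'\notin\{a,b,c\}$ such that $e_3'\in\{bw,wa\}\cap\{cw',w'b\}$. This intersection is empty, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quarter}]
Let $|T|\le n/2$. By regularity, equally many edges leave and enter $T$, and their number is at least $d|T|-|T|^2/2\ge\alpha n|T|$. So the graph is $\alpha$-cut-dense. The frame given by Theorem~\ref{thm:frame} has at most three parts, and we apply Lemma~\ref{lem:three}. In the first case we obtain a Hamilton decomposition. In the second case the triangle is locked by Fact~\ref{fact}, and Theorem~\ref{thm:frame} gives $d-1$ Hamilton cycles and a $(3,n-3)$-cycle-factor. Finally, a locked triangle clearly excludes a Hamilton decomposition.
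\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
Here $n=3r$ and $d=r$. For $G_1(r)$ take the frame $L_i=V_i$, $R_i=V_{i+1}$. For $G_2(r)$ and $G_3(r)$ take $L_i=U_i\cup\{u_{i-1}\}$ and $R_i=U_{i+1}\cup\{u_{i-1}\}$. In each case the crossing edges form one circuit, the triangle on $u_1,u_2,u_3$. This triangle is locked, so Theorem~\ref{thm:quarter} gives all assertions about these three tournaments.

Now let $G$ be a regular tripartite tournament with no Hamilton decomposition. By the preceding proof, it has a frame with $|L_i|=|R_i|=r$ for $i\in\mathbb Z_3$ whose crossing edges form a circuit $T$ which is a triangle. Let $u_i$ be the vertex of $T$ in the class $V_i$, and put $U_i=V_i\setminus\{u_i\}$. Each $L_i$ contains exactly one vertex $x_i$ of $T$, and each $R_i$ contains exactly one vertex $y_i$ of $T$. Put $L_i'=L_i\setminus\{x_i\}$ and $R_i'=R_i\setminus\{y_i\}$.

Since $G$ is $r$-regular, every vertex of $L_i'$ has outneighborhood $R_i$, and every vertex of $R_i'$ has inneighborhood $L_i$. As there are no loops, $L_i'$ and $R_i'$ are disjoint independent sets. Hence the $L_i'$ are the sets $U_1,U_2,U_3$ in some order, and so are the $R_i'$. After relabeling we have $L_i'=U_i$ and $R_i'=U_{i+1}$. Therefore
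\[
U_i\to U_{i+1},\qquad x_i\to U_{i+1},\qquad U_i\to y_i .
\]
In particular $x_i\ne u_{i+1}$ and $y_i\ne u_i$. The $x_i$ are distinct, so either $x_i=u_i$ for all $i$, or $x_i=u_{i-1}$ for all $i$.

In the first case $u_{i-1}\to U_i$, so $y_i=u_{i+1}$. Then $L_i=V_i$ and $R_i=V_{i+1}$, and the edges of $T$ are crossing only if $u_{i+1}\to u_i$. Thus $G=G_1(r)$. In the second case $u_{i+1}\to U_i$, so $y_i=u_{i-1}$. Then $G$ is $G_2(r)$ or $G_3(r)$, according to the direction of $T$.
\end{proof}

\section{Decomposing the exceptional edges}\label{sec:exceptional}

We now begin the proof of Theorem~\ref{thm:frame}. Let $G$ be a $\rho$-cut-dense $d$-regular digraph on a set $V$ of $n$ vertices, where $\rho<1$. Note that $d\ge\rho n/2$.

\subsection{The frame}

Apply Lemma~\ref{lem:partition} to the bipartite double of $G$, and let $X_1,\dots,X_m$ be the graphs induced by the parts. Put $L_p=\{v:v^+\in X_p\}$ and $R_p=\{v:v^-\in X_p\}$. Unless stated otherwise, types and the symbols $\partial$ and $\mathbf b$ refer to this frame. Each $X_p$ is $\mu$-cut-dense with minimum degree at least $d/m$, and there are at most $\eps n^2$ crossing edges, where $\eps=f(\mu)$. If $m=1$, then Lemma~\ref{lem:match}($ii$), with $\varphi(v^-)=v^+$, gives a Hamilton decomposition. So assume that $m\ge2$.

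For a crossing type $\sigma$, let $N_\sigma$ be the number of edges of that type. We use constants
\begin{equation}\label{eq:hier}
\frac1n\ll\eps\ll\frac1{K'}\ll\gamma\ll\frac1h\ll\xi\ll\theta\ll\lambda\ll\zeta\ll\delta\ll\frac1K\ll\frac1k\ll\nu\ll\mu\ll\rho,
\end{equation}
where $k,K,K'$ are integers and $h$ is a prime, such that every crossing type is either \emph{rare}, meaning $N_\sigma\le K$, or \emph{common}, meaning $N_\sigma\ge K'$. To arrange this, choose $\nu$ and $k$ given $\mu$, and then a sufficiently fast growing sequence of $\lceil(8/\rho)^2\rceil+1$ integers. For some consecutive terms $K,K'$, no $N_\sigma$ lies strictly between them. The sequence depends only on $\rho$ and $\mu$, so $f$ can be chosen in advance to make $\eps$ small enough. Put $t=\lfloor\delta n\rfloor$.

Let $\mathcal C$ be the graph on $[m]$ in which $p,q$ are adjacent if $(p,q)$ or $(q,p)$ is common. Merging the parts in each component of $\mathcal C$ gives the \emph{coarse frame}. Its crossing edges are rare, so there are at most $m^2K$ of them, a number bounded in terms of $\rho$. In each coarse part, $d$ times the difference between the sizes of the two sides is at most $m^2K<d$, so the sides have equal size. Some vertex of the $L$-side has all its outneighbors in the $R$-side, so this size is at least $d$. Hence the coarse frame is exact.

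We prove Theorem~\ref{thm:frame} for the coarse frame. Fix a partition of its crossing edges into circuits. The \emph{bundles} are these circuits and the single rare edges not contained in them. The bundles partition the rare edges, and each has at most $m$ edges.

Let $\mathcal A$ be the digraph on $[m]$ with an edge $pq$ if $p\ne q$ and $|R_p\cap L_q|\ge\mu n$. It is strongly connected. Indeed, for $\emptyset\ne I\subsetneq[m]$, at least $\rho(d/m)^2-\eps n^2\ge m^2\mu n^2$ non-crossing edges leave $\bigcup_{p\in I}L_p$. They end in sets $R_p\cap L_q$ with $p\in I$ and $q\notin I$, so one of these sets has at least $\mu n$ vertices. Fix a spanning tree of $\mathcal A$ directed towards $m$. For $p\ne m$ put $T_p=R_p\cap L_q$, where $q$ is the parent of $p$.

\subsection{Exceptional vertices and windows}

Let $S_1$ consist of the ends of the rare edges and the vertices incident with at least $\gamma N_\sigma$ edges of some common type $\sigma$. Then $|S_1|\le3m^2/\gamma$. Obtain $S$ from $S_1$ by adding all vertices incident with at least $\gamma n$ crossing edges, so that $|S|\le3\eps n/\gamma$.

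We enlarge $S$ until $|L_p\setminus S|=|R_p\setminus S|$ for all $p$. If $|R_p\setminus S|>|L_p\setminus S|$ and $|R_q\setminus S|<|L_q\setminus S|$, take a $(p,q)$-path in $\mathcal A$, and add to $S$ one new vertex of $R_i\cap L_j$ for each edge $ij$ of the path. This reduces both differences by one and leaves the others unchanged. The entries of $\mathbf b$ are at most $\eps n^2/d$ in absolute value, so at the end $|S|\le\sqrt\eps n$.

Choose a permutation $\varphi$ of $V\setminus S$ that maps each $R_p\setminus S$ onto $L_p\setminus S$ and fixes every vertex of $(R_p\cap L_p)\setminus S$. The sets $\{y^-,\varphi(y)^+\}$ are called \emph{pairs}. Two distinct pairs in the same $X_p$ never contain copies of the same vertex. An edge is \emph{special} if it is crossing, lies inside $S$, or has the form $\varphi(y)y$. There are at most $3\eps n^2$ special edges.

Let $H$ consist of the non-special edges with both ends outside $S$. Let $H_p$ be its part in $X_p$, viewed as a graph on the copies in $X_p$ of vertices outside $S$. All degrees in $H_p$ are $d\pm2\gamma n$.

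Give every pair a label from $\{0,1,\dots,k\}$. The \emph{core} $W_p$ is the union of the pairs in $X_p$ with label $0$. For $p\in[m]$ and $1\le a<b\le k$, the union of the pairs in $X_p$ with labels in $\{0,a,b\}$ is a \emph{window}. Every edge of $H$ lies in a window. Let $\cW$ be the set of windows, so $|\cW|\le mk^2$. For $Z\in\cW$, let $V(Z)$ be the set of vertices with a copy in $Z$.

\begin{claim}\label{cl:labels}
The labels can be chosen so that the following hold for all $p$ and all windows $Z$ in $X_p$.

\textnormal{(Z1)} $|V(Z)|\le7n/k$, and at most $13N_\sigma/k$ edges of any common type $\sigma$ meet $V(Z)$.

\textnormal{(Z2)} $H_p$, $H_p[Z]$ and $H_p[W_p]$ are $\nu$-cut-dense. Every copy in $H_p$ has $d/(k+1)\pm\gamma n$ neighbors in $H_p$ with each label.

\textnormal{(Z3)} $W_p$ contains a pair with $\varphi(y)\ne y$.
\end{claim}

\begin{claimproof}
Choose the labels independently and uniformly. An edge meets $V(Z)$ with probability at most $12/(k+1)$. Vertices outside $S$ are incident with fewer than $\gamma N_\sigma$ edges of type $\sigma$, so for the second part of (Z1) we may take $\sum c_i^2\le8\gamma N_\sigma^2$ in Lemma~\ref{lem:McD}. The failure probability is at most $2\exp(-1/(4\gamma k^2))$ for each $Z$ and $\sigma$. The other statements hold with high probability by Lemma~\ref{lem:robust}($i$),($ii$), the Chernoff bound and $|R_p\setminus L_p|\ge\mu n$.
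\end{claimproof}

\subsection{Partial factors}

A \emph{partial factor} is a digraph $Q$ on $V$ with $\Delta^0(Q)\le1$ and $\partial Q=\mathbf b$. It need not be a subgraph of $G$. A copy is \emph{open} in $Q$ if it has degree zero in $Q$. The condition $\partial Q=\mathbf b$ says that the two classes of each $X_p$ contain equally many open copies.

\begin{lemma}\label{lem:partial}
The edges of $G$ outside $H$ can be partitioned into partial factors $Q_1,\dots,Q_d$, and there are disjoint sets $J_Z\subseteq[d]$ of size $t$ for $Z\in\cW$, such that the following hold.

\textnormal{(Q1)} No copy of a vertex of $S$ is open in any $Q_i$.

\textnormal{(Q2)} $e(Q_i)\le3\sqrt\eps n$, and each vertex outside $S$ lies in $V(Q_i)$ for at most $2\gamma n$ indices $i$.

\textnormal{(Q3)} Every cycle of every $Q_i$ is contained in a bundle.

\textnormal{(Q4)} If $j\in J_Z$, then $Q_j$ has no cycle and $V(Q_j)\cap V(Z)=\emptyset$.
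\end{lemma}

\begin{proof}
We first divide the special edges into groups. There is one \emph{small} group for each window, one small group for each bundle, and two \emph{large} groups, indexed by $+$ and $-$. Let $s\le mk^2+m^2K$ be the number of small groups. Put $d_g=t$ for every small group $g$, and choose integers $d_+,d_-$ with $|d_+-d_-|\le1$ and $d_++d_-+st=d$. Let $C_g$ be the bundle belonging to $g$, or the empty set if there is none.

\begin{claim}\label{cl:groups}
The special edges can be partitioned into sets $E_g$ such that $\partial E_g=d_g\mathbf b$, $\Delta^0(E_g)\le d_g$, $|E_g|\le d_g\sqrt\eps n/2$, and every cycle of $E_g$ lies in $C_g$. Moreover, $V(E_Z)\cap V(Z)=\emptyset$ for every window $Z$.
\end{claim}

\begin{claimproof}
Throughout this proof, $\sigma$ ranges over the common types.

\step{The numbers.} We find integers $n_\sigma^g$ with
\begin{equation}\label{eq:numbers}
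n^g_\sigma=(d_g/d\pm\gamma)N_\sigma,\qquad\sum_gn^g_\sigma=N_\sigma,\qquad\partial C_g+\sum_\sigma n^g_\sigma\,\partial\sigma=d_g\mathbf b.
\end{equation}
For every group $g$ other than $-$, start with $n^g_\sigma=\lfloor d_gN_\sigma/d\rfloor$. Since $\partial E(G)=d\mathbf b$, the error in the last equation is an integer vector of $\ell_1$-norm at most $4m^2K$. Its entries sum to zero on each component of $\mathcal C$, because this holds for $\mathbf b$, $\partial C_g$ and $\partial\sigma$. So the error can be removed by changing the numbers $n^g_\sigma$ along a spanning forest of $\mathcal C$, each by at most $4m^2K$. Define $n^-_\sigma$ by the middle equation. The last equation then also holds for the group $-$, and the first holds since $N_\sigma\ge K'$.

\step{Two orders.} Independently assign a real number to each vertex: $0$ to the vertices of $S_1$, a uniform element of $[-1,1]$ to those of $S\setminus S_1$, and a uniform element of $[-2,-1]\cup[1,2]$ to the others. Breaking ties in a fixed way gives a linear order $\pi$ of $V$. Let $\pi'$ be an independent order of the same kind. Let $E^+_\sigma$ and $E^-_\sigma$ be the sets of edges of type $\sigma$ that go forward and backward in $\pi$, respectively. Let $A^\pm_\sigma$ consist of the edges of $E^\pm_\sigma$ that go forward in $\pi'$ and do not lie inside $S_1$.

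An edge not inside $S_1$ goes forward with probability $1/2$ in each order, and $|S_1|^2\le\gamma N_\sigma$. By Lemma~\ref{lem:McD} with $\sum c_i^2\le2\gamma N_\sigma^2$, with probability at least $0.9$ we have, for all $\sigma$,
\begin{equation}\label{eq:halves}
|E^\pm_\sigma|=(1/2\pm\gamma^{1/3})N_\sigma\quad\text{and}\quad|A^\pm_\sigma|=(1/4\pm\gamma^{1/3})N_\sigma.
\end{equation}
Let $d_\sigma(x)$ be the number of edges of type $\sigma$ at a copy $x$. With high probability,
\begin{equation}\label{eq:stars}
d_{E^\pm_\sigma}(x)\le d_\sigma(x)/2+\gamma n\quad\text{and}\quad d_{A^\pm_\sigma}(x)\le d_\sigma(x)/4+\gamma n
\end{equation}
for all $x$ and $\sigma$. This is trivial for copies of vertices outside $S$. For a copy of a vertex in $S$, its edges to $V\setminus S$ are classified by independent fair choices, and it has at most $|S|$ other edges. Fix orders satisfying \eqref{eq:halves} and \eqref{eq:stars}. Recall that $\sum_\sigma d_\sigma(x)\le(1-1/m)d$.

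\step{The edges.} For the small groups $g$, write $n^g_\sigma=a^{g,+}_\sigma+a^{g,-}_\sigma$ with integers satisfying
\[
\sum_{g\text{ small}}a^{g,\pm}_\sigma=|E^\pm_\sigma|-n^\pm_\sigma\quad\text{and}\quad a^{g,\pm}_\sigma=\Bigl(\frac t{2d}\pm\gamma^{1/4}\Bigr)N_\sigma .
\]
To do this, take $a^{g,+}_\sigma=\lfloor n^g_\sigma/2\rfloor$ for all small groups but one, and let the first equation determine the last value. The estimates follow from \eqref{eq:numbers} and \eqref{eq:halves}.

Treat the small groups in turn. For each $\sigma$ and each sign, choose $a^{g,\pm}_\sigma$ edges uniformly at random among the edges of $A^\pm_\sigma$ that have not been chosen before and, if $g$ is a window $Z$, avoid $V(Z)$. Let $E_g$ consist of these edges and $C_g$. By (Z1) and \eqref{eq:halves}, at least $(1/4-14/k)N_\sigma$ edges are available for each choice. So each edge is chosen for $g$ with probability at most $(2t/d)(1+100/k)$, whatever the earlier choices. By \eqref{eq:stars}, the expected number of edges chosen for $g$ at a given copy is at most
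\[
\frac{2t}d\Bigl(1+\frac{100}k\Bigr)\Bigl(\Bigl(1-\frac1m\Bigr)\frac d2+2m^2\gamma n\Bigr)\le\Bigl(1-\frac1{2m}\Bigr)t.
\]
By the hypergeometric Chernoff bound, we can therefore make the choices so that $\Delta^0(E_g)\le t$. The set $S_1$ is an interval of $\pi'$ containing $V(C_g)$. All edges of $E_g\setminus C_g$ go forward in $\pi'$, and none lies inside $S_1$. Hence every cycle of $E_g$ lies in $C_g$.

Let $E_+$ and $E_-$ consist of the remaining special edges that go forward and backward in $\pi$, respectively. Both are acyclic, and by \eqref{eq:stars},
\[
\Delta^0(E_\pm)\le(1-1/m)d/2+m^2\gamma n+|S|+1\le d_\pm.
\]
Every $E_g$ has exactly $n^g_\sigma$ edges of each common type $\sigma$, so $\partial E_g=d_g\mathbf b$ by \eqref{eq:numbers}. Finally, $|E_g|\le2t\eps n^2/d+m$ for a small group, and $|E_\pm|\le3\eps n^2$.
\end{claimproof}

Next we split each $E_g$ into $d_g$ partial factors. Form a network on the copies and new nodes $z_p,z_p'$ for $p\in[m]$. It has arcs $z_pv^+$ for $v\in L_p$, arcs $v^+w^-$ for $vw\in E_g$, arcs $w^-z_q'$ for $w\in R_q$, and arcs $z_p'z_p$. For each edge $vw\in E_g$ of type $(p,q)$, send one unit along $z_pv^+w^-z_q'z_q$. The net outflow at $z_p$ is the $p$th entry of $d_g\mathbf b$, and it is zero at all other nodes. Apply Lemma~\ref{lem:flow} with $d_g$ summands. The arcs $z_pv^+$ and $w^-z_q'$ carry at most $d_g$ units, so each summand defines a partial factor. The arcs $z_p'z_p$ show that it has at most $|E_g|/d_g+m\le\sqrt\eps n$ edges. Let $Q_1,\dots,Q_d$ be all these partial factors, and let $J_Z$ index those coming from $E_Z$.

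It remains to distribute the non-crossing edges between $S$ and $V\setminus S$. Treat the copies $x$ of vertices of $S$ in turn. The number of undistributed edges at $x$ equals the number of indices $i$ for which $x$ is open in $Q_i$, and this number is at least $d/(2m)$. Call such an edge \emph{compatible} with such an index $i$ if its other end lies outside the current set $V(Q_i)$, and also outside $V(Z)$ when $i\in J_Z$. The bounds in (Q2) hold throughout, since each $Q_i$ gains at most $2|S|$ edges and a vertex outside $S$ is incident with at most $\gamma n+2+2|S|$ edges outside $H$. So an index is incompatible with at most $8n/k$ edges, and an edge is incompatible with at most $2\gamma n+t|\cW|$ indices. Both numbers are less than $d/(4m)$. By Hall's theorem there is a compatible bijection, and we add each edge to its partial factor. The new edge is non-crossing and attaches a previously isolated vertex, so it changes no $\partial Q_i$ and creates no cycle. At the end, (Q1)--(Q4) hold.
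\end{proof}

\section{Completing the decomposition}\label{sec:complete}

We keep the notation of Section~\ref{sec:exceptional}. The following lemma turns one partial factor into a cycle factor.

\begin{lemma}\label{lem:close}
Let $1/N\ll\eta\ll\kappa$. Let $Q$ be a partial factor with an isolated vertex in $T_p$ for every $p\ne m$. Let $D\subseteq H$ be such that, for every $p$, the open copies in $X_p$ induce in $D$ a $(\kappa,\eta)$-graph on at least $N$ vertices. Then edges of $D$ can be added to $Q$ so that all paths and isolated vertices of $Q$ are joined into a single cycle.
\end{lemma}

\begin{proof}
Regard isolated vertices as paths, and treat the indices $p$ in an order in which each precedes its parent. At step $p$, put $\psi(y^-)=x^+$ for every current path that starts at some $y\in R_p$ and ends at some $x\in L_p$. Extend $\psi$ arbitrarily to a bijection between the open copies in the two classes of $X_p$. Lemma~\ref{lem:match}($i$) gives a perfect matching $M\subseteq D$ of these copies such that $M\cup\psi$ is a single cycle. Add $M$ to $Q$.

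If $p\ne m$, then the given vertex of $T_p$ is still isolated before this step, as neither $p$ nor its parent has been treated. It lies in $R_p\setminus L_p$, so $\psi$ had to be extended. Hence adding $M$ creates no cycle. If $p=m$, then all open copies lie in $X_m$, and $M$ joins all the paths into one cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
We extend each $Q_i$ from Lemma~\ref{lem:partial} to a cycle factor of $G$ with exactly one more cycle than $Q_i$, in such a way that these factors are edge-disjoint. By (Q3), this proves the theorem. Put $J=\bigcup_ZJ_Z$ and $I=[d]\setminus J$, and let $w(x)$ be the number of windows containing the copy $x$.

\step{Step 1. Reserving edges.}
Put $\beta=(k+1)t/(3d)$. Each edge of $H$ independently selects at most one of the windows containing it, each with probability $\beta$. This is possible because $k^2\beta<1$. Let $B_Z$ be the graph on $Z$ formed by the edges that select $Z$. For every edge of $H$ fix in advance one window containing it, its \emph{home}, and let $\Gamma$ consist of the edges that select their home. By (Z2), Lemma~\ref{lem:robust}($iii$) and the Chernoff bound, we may assume the following for all $p$ and all windows $Z$ in $X_p$.

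\smallskip
(B1) $B_Z$ and $B_Z[W_p]$ are $\delta^2$-cut-dense. Every copy in $Z$ has degree $t\pm\gamma n$ in $B_Z$, with $t/3\pm\gamma n$ of its neighbors in $W_p$.

(B2) The spanning subgraph $\Gamma_p=\Gamma\cap H_p$ of $H_p$ is $\delta^2$-cut-dense, with degrees $\beta d\pm\gamma n$.
\smallskip

The union $B$ of the graphs $B_Z$ has maximum degree at most $\sqrt\delta n$, and $|J|\le\sqrt\delta n$.

\step{Step 2. Linking the pairs of each window.}
For every $Z\in\cW$ and $j\in J_Z$, we extend $Q_j$ by edges of $H\setminus B$ to a collection $P_j$ of vertex-disjoint paths covering $V$. It will consist of one path from $y$ to $\varphi(y)$ for each pair $\{y^-,\varphi(y)^+\}$ of $Z$, this path being trivial when $\varphi(y)=y$. The $P_j$ will be edge-disjoint. The point is that all $j\in J_Z$ link the copies of $Z$ in the same way.

Treat the indices $j\in J$ in turn, and let $D$ consist of the edges of $H\setminus B$ that are still unused. List the pairs of $Z$ as $\{y_i^-,x_i^+\}$ for $i\in[z]$, where $x_z\ne y_z$; this is possible by (Z3). For each $i<z$ with $x_i\ne y_i$, choose a $(y_i,x_i)$-path in $D$ of length at most $1/\nu$ whose internal vertices avoid $V(Z)\cup V(Q_j)$ and the paths chosen before. This can be done by Lemma~\ref{lem:robust}($i$) applied to $G$. Indeed, fewer than $n/\sqrt k$ vertices are forbidden, including those of $S$, and the edges of $G-S$ outside $D$ form a graph with $\Delta^0\le3\sqrt\delta n$.

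Add the auxiliary edges $x_zy_1,x_1y_2,\dots,x_{z-1}y_z$, which are non-crossing. This gives a single path from $x_z$ to $y_z$, disjoint from $V(Q_j)$ by (Q4). Its union $Q$ with $Q_j$ is a partial factor with no cycle and with $|V(Q)|\le n/\sqrt k$. By Lemma~\ref{lem:robust}($i$) applied to $X_p$, the open copies in each $X_p$ induce a $(\nu,k^{-1/3})$-graph in $D$. So Lemma~\ref{lem:close} extends $Q$ to a Hamilton cycle. Deleting the auxiliary edges leaves the required $P_j$.

\step{Step 3. Almost spanning path systems for the indices in $I$.}
Let $H'$ be obtained from $H$ by deleting $B$ and the edges of all $P_j$, and put $d'=|I|=d-t|\cW|$. Consider a copy $x$ of a vertex outside $S$. It has degree $t(|\cW|-w(x))$ in $\bigcup_{j\in J}P_j$, degree $w(x)t\pm k^2\gamma n$ in $B$, and degree at most $2\gamma n$ in $\bigcup_{i\in I}Q_i$. Hence its degree in $H'$ is $d'\pm\sqrt\gamma n$.

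By a random choice, partition $V\setminus S$ into sets $Y_a$, $a\in\mathbb Z_h$, so that each such copy has $(d'\pm2\sqrt\gamma n)/h$ neighbors in $H'$ in each set. For each nonzero $c\in\mathbb Z_h$, consider the edges of $H'$ going from $Y_a$ to $Y_{a+c}$ for some $a$. By K\"onig's theorem, they split into $\lfloor d'/(h-1)\rfloor$ matchings of the bipartite double. Adding empty matchings, we obtain $d'$ edge-disjoint matchings such that each copy in $H$ is missed by at most $2n/h$ of them. As $h$ is prime, every cycle of $G$ contained in one of these matchings meets all the sets $Y_a$.

Assign the matchings to the indices in $I$ by a uniformly random bijection, and choose $a_i\in\mathbb Z_h$ independently and uniformly for $i\in I$. Obtain $M_i$ from the matching assigned to $i$ by deleting the edges that enter $Y_{a_i}$ or meet $V(Q_i)$. Then $M_i$ is a union of vertex-disjoint paths. A given copy has different partners in different matchings. So by (Q2), the expected number of indices for which it loses its edge is at most $n/h+2\gamma n+6\sqrt\eps n$. By Lemma~\ref{lem:McD}, we may assume that each copy in $H$ is missed by at most $4n/h$ of the $M_i$.

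Call $i\in I$ \emph{thin} if $M_i$ misses more than $\xi n$ copies in $H$. There are at most $8n/(h\xi)\le\xi n$ thin indices.

\step{Step 4. The cycle factors for the indices in $I$.}
For thin $i$ put $F_i=Q_i$. For the other $i\in I$, obtain $F_i$ from $Q_i\cup M_i$ by deleting each edge of $M_i$ independently with probability $\theta$. Each $F_i$ is a partial factor with the same cycles as $Q_i$. With high probability,
\begin{equation}\label{eq:load}
\text{every copy is open in at most $4n/h+\xi n+3\theta n/2\le2\theta n$ of the $F_i$.}
\end{equation}
With high probability each $F_i$ also has an isolated vertex in each $T_p$. Indeed, $T_p\setminus V(Q_i)$ contains $\mu n/6$ vertices that are pairwise non-adjacent in $M_i$, and these are isolated independently, each with probability at least $\theta^2$.

We reveal the $F_i$ one at a time and close each of them with unused edges of $\Gamma$. Suppose that the indices treated before $i$ do not violate \eqref{eq:load}. Then the unused part $\Gamma_p'$ of $\Gamma_p$ has degrees $\beta d\pm3\theta n$, and it is $\sqrt\zeta$-cut-dense by (B2) and Lemma~\ref{lem:robust}($i$). It does not depend on $F_i$. We claim that, with high probability, the open copies of $F_i$ in $X_p$ induce a $(\zeta,\sqrt\theta)$-graph in $\Gamma'_p$ on at least $\theta d/m$ vertices.

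If $i$ is thin, this follows from (Q2) and Lemma~\ref{lem:robust}($i$). Otherwise, apply Lemma~\ref{lem:robust}($ii$) with the edges of $M_i$ as blocks, retaining those that were deleted from $M_i$. At most $\xi n$ copies lie outside the blocks, so the graph in question is $\zeta$-cut-dense. By the Chernoff bound it has at least $\theta d/m$ vertices, and all its degrees are $\theta\beta d\pm4\theta^2n$. This proves the claim.

Thus Lemma~\ref{lem:close} applies to $F_i$. By a union bound, with high probability all these steps succeed and \eqref{eq:load} holds. Fix such an outcome. We now have the required cycle factors for all $i\in I$, and they use at most $2\theta n$ edges of $B$ at each copy.

\step{Step 5. Distributing the remaining edges among the windows.}
Let $H^*\subseteq H$ consist of the edges that lie neither in these cycle factors nor in any $P_j$. Each copy $x$ has degree exactly
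\[
d-d'-t(|\cW|-w(x))=w(x)t
\]
in $H^*$. By (B1) and Step~4, at most $3\theta n$ of these edges lie outside $B$. Let $H_Z$ consist of the edges of $H^*\cap B_Z$ and the edges of $H^*\setminus B$ with home $Z$. The graphs $H_Z$ partition $H^*$, and each has degrees $t\pm4\theta n$ on its window. We move edges between them to make them all $t$-regular.

First consider a copy $x$ of $H_p$ outside the core. An edge from $x$ to $W_p$ lies in every window containing $x$. So by moving at most $4k\theta n$ such edges from windows in which $x$ has degree above $t$ to windows in which it has degree below $t$, we can give $x$ degree exactly $t$ in all of them. This affects no other copy outside the core. Do this for all such $x$, never using a copy in a core that has already taken part in $\sqrt\theta n$ moves. There are at most $8k\theta n^2$ moves in total, so this excludes at most $8k\sqrt\theta n$ copies. By (B1), $x$ always has at least $t/4$ neighbors in the core in each relevant $H_Z$, so a suitable edge exists. Afterwards $H_Z\triangle B_Z$ has maximum degree at most $2\sqrt\theta n$ for each $Z$.

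Now fix $p$, put $N=|W_p|\ge d/k$, and fix one window $Z_0$ in $X_p$. For each other window $Z$ in $X_p$, the function $f_Z(x)=d_{H_Z}(x)-t$ vanishes outside $W_p$ and is at most $3\sqrt\theta n$ in absolute value. It has equal sums on the two classes, because $Z$ is a union of pairs. Treat these windows in turn. By Lemma~\ref{lem:degree}, choose a spanning subgraph of $H_Z[W_p]$ with degrees $\lfloor\lambda N\rfloor+f_Z(x)$ and a $\lfloor\lambda N\rfloor$-regular spanning subgraph of $H_{Z_0}[W_p]$. Exchange these two subgraphs between $H_Z$ and $H_{Z_0}$. This makes $H_Z$ $t$-regular.

Throughout this process, each $H_{Z'}$ differs from $B_{Z'}$ by a graph of maximum degree at most $3k^2\lambda n$, and $H_{Z'}[W_p]$ has degrees $t/3\pm4k^2\sqrt\theta n$. By (B1) and Lemma~\ref{lem:robust}($i$), $H_{Z'}$ is therefore $\zeta$-cut-dense and $H_{Z'}[W_p]$ is a $(\zeta,\theta^{1/3})$-graph. This justifies each use of Lemma~\ref{lem:degree}. At the end $H_{Z_0}$ is also $t$-regular, since every copy $x$ has total degree $w(x)t$.

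\step{Step 6. The Hamilton cycles for the indices in $J$.}
Each $H_Z$ is now a $t$-regular $\zeta$-cut-dense bipartite graph on $Z$. It contains no edge $\varphi(y)y$, since such edges are special. By Lemma~\ref{lem:match}($ii$), it decomposes into $t$ perfect matchings, each of which forms a single cycle with the pairs of $Z$. Assign these matchings bijectively to the indices $j\in J_Z$. The paths of $P_j$ join exactly these pairs and cover $V$, so $P_j$ and its matching form a Hamilton cycle of $G$. Together with the cycle factors from Step~4, these cycles give the required decomposition of $G$.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{Camion}
P. Camion, Chemins et circuits hamiltoniens des graphes complets,
\emph{C. R. Acad. Sci. Paris} 249 (1959), 2151--2152.

\bibitem{CWWY}
Y. Chang, Z. Wang, S. Wei, and J. Yan, Cycles in regular multipartite tournaments,
arXiv:2611.06468 (2026).

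\bibitem{CKLOT}
B. Csaba, D. K\"uhn, A. Lo, D. Osthus, and A. Treglown, Proof of the 1-factorization and Hamilton decomposition conjectures,
\emph{Mem. Amer. Math. Soc.} 244 (2016), no. 1154.

\bibitem{DBLPPS}
F. Di Braccio, J. Lada, V. Patel, Y. Pehova, and J. Skokan, Hamilton decompositions of regular tripartite tournaments,
arXiv:2507.12460 (2025).

\bibitem{FLS}
A. Ferber, E. Long, and B. Sudakov, Counting Hamilton decompositions of oriented graphs,
\emph{Int. Math. Res. Not.} 2018, 6908--6933.

\bibitem{GGKLO}
A. Gir\~ao, B. Granet, D. K\"uhn, A. Lo, and D. Osthus, Path decompositions of tournaments,
\emph{Proc. Lond. Math. Soc.} 126 (2023), 429--517.

\bibitem{Granet}
B. Granet, Hamilton decompositions of regular bipartite tournaments,
arXiv:2209.02988 (2022).

\bibitem{GL}
V. Gruslys and S. Letzter, Cycle partitions of regular graphs,
\emph{Combin. Probab. Comput.} 30 (2021), 526--549.

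\bibitem{Jackson}
B. Jackson, Long paths and cycles in oriented graphs,
\emph{J. Graph Theory} 5 (1981), 145--157.

\bibitem{JLR}
S. Janson, T. \L uczak, and A. Ruci\'nski, \emph{Random Graphs}, Wiley, New York, 2000.

\bibitem{KLOS}
D. K\"uhn, A. Lo, D. Osthus, and K. Staden, The robust component structure of dense regular graphs and applications,
\emph{Proc. Lond. Math. Soc.} 110 (2015), 19--56.

\bibitem{KO13}
D. K\"uhn and D. Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments,
\emph{Adv. Math.} 237 (2013), 62--146.

\bibitem{KO14}
D. K\"uhn and D. Osthus, Hamilton decompositions of regular expanders: applications,
\emph{J. Combin. Theory Ser. B} 104 (2014), 1--27.

\bibitem{KOT}
D. K\"uhn, D. Osthus, and A. Treglown, Hamiltonian degree sequences in digraphs,
\emph{J. Combin. Theory Ser. B} 100 (2010), 367--380.

\bibitem{LPY}
A. Lo, V. Patel, and M. A. Y{\i}ld{\i}z, Cycle partitions in dense regular digraphs and oriented graphs,
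arXiv:2309.11677 (2023).

\bibitem{McD}
C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics 1989},
Cambridge Univ. Press, 1989, 148--188.

\bibitem{Yeo}
A. Yeo, One-diregular subgraphs in semicomplete multipartite digraphs,
\emph{J. Graph Theory} 24 (1997), 175--185.

\end{thebibliography}
}
\end{document}
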